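\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}
\numberwithin{lem}{section}

\begin{document}

\title[A superlinear lower bound for resonances in a strip]{A superlinear lower bound for resonances in a strip on arithmetic convex cocompact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
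We count the scattering resonances of a convex cocompact hyperbolic manifold $\Gamma\backslash\HH^{n+1}$ in vertical strips. The fractal Weyl conjecture predicts about $T^{1+\delta}$ resonances up to height $T$, where $\delta$ is the dimension of the limit set, but the general lower bound, which goes back to Guillop\'e and Zworski, is sublinear. We prove that the count in some fixed strip is not $\mathcal O(T)$ whenever $\Gamma$ is a non-elementary subgroup of an arithmetic lattice of simplest type. This holds in every dimension and for every $\delta>0$. More precisely, either some strip contains $T^{1+\kappa}$ resonances along a sequence of heights, or the count is superlinear to the right of every line $\re s=\sigma$ with $\sigma<\delta/2$. For subgroups of the modular group with $\delta>3/4$, we obtain the lower bound $T^{2\delta-1/2}(\log T)^{-2}$ at all large heights.
\end{abstract}

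\maketitle

\section{Introduction}
\label{introduction}

Let $\Gamma$ be a non-elementary, torsion-free, convex cocompact group of orientation preserving isometries of $\HH^{n+1}$, $n\ge1$, such that $X=\Gamma\backslash\HH^{n+1}$ has infinite volume. Write $\delta\in(0,n)$ for the Hausdorff dimension of its limit set and $\Delta_X$ for the nonnegative Laplacian. The resolvent
\[
\big(\Delta_X-s(n-s)\big)^{-1}:C_c^\infty(X)\to C^\infty(X)
\]
continues meromorphically from $\re s>n/2$ to $\C$, and its poles are called the \textit{resonances} of $X$. Their real parts govern the decay of waves, so it is natural to count them in strips. We study the function
\[
N(\sigma,T)=\#\{\text{resonances } s:\ \re s\ge\sigma,\ 1\le \im s\le T\},
\]
with multiplicities included, as $T\to\infty$ with $\sigma$ fixed.

For every $\sigma$ one has the upper bound
\begin{equation}\label{upper}
N(\sigma,T)=\mathcal O(T^{1+\delta}).
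\end{equation}
Fractal bounds of this type originate with Sj\"ostrand \cite{Sj}. The estimate \eqref{upper} is due to Zworski \cite{Zw} for surfaces, to Guillop\'e, Lin and Zworski \cite{GLZ} for Schottky manifolds, and to Datchev and Dyatlov \cite{DD} in general. Refinements in narrow strips can be found in \cite{Na14,Dy,Cu,So}. The fractal Weyl conjecture \cite{LSZ,GLZ} asserts that the exponent $1+\delta$ is attained once the strip is wide enough.

Much less is known about lower bounds. Guillop\'e and Zworski \cite{GZ99} proved for surfaces that for each $\ve>0$ there is an $A>0$ with
\begin{equation}\label{GZ}
\limsup_{T\to\infty}\frac{N(-A,T)}{T^{1-\ve}}=\infty,
\end{equation}
and Perry \cite{Pe} treated higher dimensions. These arguments use the iterates of one closed geodesic. They apply equally well to a hyperbolic cylinder, where the count is linear, and so they cannot produce superlinear growth. The same is true of the analogous bound of Jin and Zworski \cite{JZ} for Anosov flows. Jakobson and Naud \cite{JN10} obtained local results for surfaces with large limit sets. For $\delta>1/2$, they found a sequence of unit discs in a logarithmic neighborhood of the line $\re s=1/2$ in which the number of resonances grows like a power of $\log T$. For subgroups of certain arithmetic groups with $\delta>3/4$, they improved this to $T^{2\delta-3/2-\ve}$. These are statements about exceptional heights. Apart from the degenerate case in which the limit set is a round sphere, we know of no earlier result giving more than linearly many resonances in a strip on a convex cocompact hyperbolic manifold.

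We prove such a result for arithmetic groups. Let $\mathbb K\subset\R$ be a totally real number field with ring of integers $\mathcal O_{\mathbb K}$. Let $\mathbf q$ be a quadratic form over $\mathbb K$ of signature $(n+1,1)$ which is definite at the other real places. We call $X$ \textit{arithmetic} if a finite index subgroup of $\Gamma$ is conjugate to a subgroup of $O(\mathbf q,\mathcal O_{\mathbb K})$ for some such $\mathbb K$ and $\mathbf q$. This covers the convex cocompact subgroups of all arithmetic lattices of simplest type, in particular those of all arithmetic Fuchsian groups and of the Bianchi groups.

\begin{thm}\label{main}
Let $X$ be an arithmetic convex cocompact manifold as above. Then there exists $A>0$ such that
\[
\limsup_{T\to\infty}\frac{N(-A,T)}{T}=\infty.
\]
Moreover, for every $K>0$ there are $A_K,T_K>0$ such that $N(-A_K,T)\ge KT$ for all $T\ge T_K$.
\end{thm}

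No assumption is made on the size of $\delta$. We deduce Theorem \ref{main} from the following alternative, which also gives information about the position of the resonances.

\begin{thm}\label{alternative}
Let $X$ be as in Theorem \ref{main}, and let $\sigma<\delta/2$ and $K>0$. There exist $A,\kappa,T_0>0$ such that for each $T\ge T_0$, at least one of the inequalities
\[
N(\sigma,T)\ge KT,\qquad N(-A,T)\ge T^{1+\kappa}
\]
holds.
\end{thm}

The threshold $\delta/2$ also occurs in a conjecture of Jakobson and Naud \cite{JN12}. They predict that the half-plane $\re s\ge\sigma$ contains finitely many resonances when $\sigma>\delta/2$ and infinitely many when $\sigma<\delta/2$. See \cite{BD,CD} for results toward the first half. Toward the second half, they proved for surfaces that there are infinitely many resonances if $\delta\le1/2$ and $\sigma<\delta/2-\delta^2$, and, in the arithmetic case, if $\delta>1/2$ and $\sigma<\delta/2-1/4$. Letting $K\to\infty$ in Theorem \ref{alternative} links this problem to the growth of the counting function.

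\begin{cor}\label{cor}
For $X$ as in Theorem \ref{main}, at least one of the following statements is true.
\begin{enumerate}
\item[(i)] For every $\sigma<\delta/2$, we have $N(\sigma,T)/T\to\infty$ as $T\to\infty$.
\item[(ii)] There are $A,\kappa>0$ such that $N(-A,T)\ge T^{1+\kappa}$ for arbitrarily large values of $T$.
\end{enumerate}
\end{cor}

Either statement implies the first assertion of Theorem \ref{main}. The second assertion follows from Theorem \ref{alternative} with $\sigma=0$. When the limit set is large, a simpler argument establishes (ii) with an explicit exponent.

\begin{thm}\label{power}
Suppose that $n=1$, $\Gamma\subset\mathrm{PSL}_2(\Z)$, and $\delta>3/4$. Then there are $c,T_0>0$ such that
\[
N(0,T)\ge \frac{c\,T^{2\delta-\frac12}}{(\log T)^2}
\]
for all $T\ge T_0$.
\end{thm}

Thus the local density which Jakobson and Naud found at exceptional heights is attained on average, and within a fixed strip. As in \cite{JN10}, the source of the exponent is the large multiplicity of the length spectrum. Its use in lower bounds goes back to Selberg (see \cite{He}).

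Our results fall short of the fractal Weyl conjecture in two respects. The superlinear growth in Theorem \ref{main} comes with no rate, and the exponent in Theorem \ref{power} is smaller than $1+\delta$. Also, arithmeticity is essential to the proof, and we do not improve \eqref{GZ} for general $\Gamma$.

\subsection{Outline of the Proof of Theorem \ref{alternative}}
The trace formula equates a measure $\sum_\ell w_\ell\delta_\ell$, carried by the lengths of closed geodesics, with a sum of exponentials $e^{\rho t}$ over the resonances. We regard both sides as Hankel kernels by setting $t=x+y$. Each resonance then contributes an operator of rank one, as in Kronecker's theorem on Hankel matrices of finite rank (see \cite{Pel}). It therefore suffices to show that the geodesic side, restricted to frequencies in $[T,2T]$, is far from every operator of small rank. An advantage of working with rank is that it is unaffected by the unknown sizes of the terms $e^{\rho t}$ and by cancellation among them.

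We restrict $x$ and $y$ to an interval of length comparable to a large constant $R$. The second and fourth Schatten norms then show that the rank is at least of order $RT$, provided that the equation $\ell_1+\ell_3=\ell_2+\ell_4$ has few nontrivial solutions. On an arithmetic manifold, incommensurable lengths are linearly independent over $\Q$. As a result, the nontrivial solutions in our window come from finitely many arithmetic progressions, whose number depends on $R$.

The main difficulty is that known multiplicity bounds allow these progressions to outweigh all other lengths by an exponential factor. We remove them by multiplying the measure by $1-e^{-i\xi t}$, where $\xi$ is chosen by Dirichlet's box principle. This at most doubles the rank, however many progressions are removed. A high moment estimate, of the kind used in Chang's theorem on large Fourier coefficients \cite{Ch}, shows that $\xi$ can be chosen so that the remaining lengths survive.

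For $\xi$ to be smaller than $T$, we must work at times $t\approx B^{-1}\log T$, where $B$ depends on $R$. At such short times, resonances lying deep in the left half-plane need not be negligible. However, they can only matter if there are at least $T^{1+\kappa}$ of them, and this is the origin of the alternative.

\subsection{Organization of the Paper}
Section \ref{trace} contains the trace formula and the properties of the length spectrum that we need. The frequency shift is constructed in Section \ref{shift}, and Theorem \ref{alternative} is proved in Section \ref{moments}. Section \ref{power_proof} contains the proof of Theorem \ref{power}. Appendix \ref{singular} records an inequality for singular values, and Appendix \ref{salem} gives the proof of the arithmetic lemma stated in Section \ref{trace}.

\section{Resonances and the Length Spectrum}
\label{trace}

For a primitive oriented closed geodesic $\gamma$, let $\ell_\gamma$ be its length and $O_\gamma\in SO(n)$ its holonomy. Let $\LL$ be the set of all numbers $m\ell_\gamma$ with $m\ge1$, without multiplicity. The Selberg zeta function $Z$ of $X$ is holomorphic and nonzero for $\re s>\delta$, where it satisfies
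\[
\frac{Z'(s)}{Z(s)}=\sum_{\ell\in\LL}w_\ell e^{-s\ell},\qquad
w_\ell=\sum_{(\gamma,m):\,m\ell_\gamma=\ell}\frac{\ell_\gamma}{\det(1-e^{-\ell}O_\gamma^m)}.
\]

We use two published results. The first is that $Z$ is a quotient of entire functions of finite order, that it has no non-real poles, and that its non-real zeros are exactly the non-real resonances, with the same multiplicities \cite{PP,BO,Gu}. We let $\rho$ run over the zeros and poles of $Z$ and write $m_\rho\in\Z$ for the order of $Z$ at $\rho$. Then $\re\rho<n$, and there is an integer $p\ge1$ such that
\begin{equation}\label{global}
\sum_{|\rho|\le r}|m_\rho|\le Cr^p,\qquad r\ge1.
\end{equation}
For surfaces one may take $p=2$ (see \cite{GZ97,Bo}).

The second result is the prime geodesic theorem with an exponential error term,
\[
\#\{\gamma:\ell_\gamma\le t\}=\operatorname{li}(e^{\delta t})+\mathcal O(e^{(\delta-c)t})\quad\text{for some }c>0,
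\]
which is due to Naud \cite{Na05} for surfaces and to Stoyanov \cite{St} in all dimensions. The determinants in $w_\ell$ are bounded above and below, the jumps of the counting function are bounded by its error term, and only $\mathcal O(te^{\delta t/2})$ pairs $(\gamma,m)$ with $m\ge2$ have $m\ell_\gamma\le t$. Hence there are $c_0,c_1>0$ such that, for all $\ell\in\LL$ and all large $t$,
\begin{equation}\label{weights}
c_0\le w_\ell\le Ce^{(\delta-c_1)\ell},\qquad
\sum_{|\ell-t|\le1}w_\ell\ge c\,e^{\delta t},\qquad
\sum_{\ell\le t}w_\ell\le Ce^{\delta t}.
\end{equation}
In particular, $\LL\cap[0,t]$ has $\mathcal O(e^{nt})$ elements.

The following form of the trace formula is standard (compare \cite{GZ99,Pe}).

\begin{lem}\label{explicit}
For $\varphi\in C_c^\infty((0,\infty))$, we have
\[
\sum_{\ell\in\LL}w_\ell\varphi(\ell)=\sum_\rho m_\rho\int\varphi(x)e^{\rho x}\,dx.
\]
\end{lem}

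\begin{proof}
By Hadamard factorization, for a large integer $j$ and $\re s=n+1$,
\[
\sum_{\ell}\ell^jw_\ell e^{-s\ell}=\sum_\rho\frac{j!\,m_\rho}{(s-\rho)^{j+1}}=\sum_\rho m_\rho\int_0^\infty x^je^{\rho x}e^{-sx}\,dx.
\]
By \eqref{global}, the middle series converges absolutely and the sum of its absolute values grows at most polynomially in $s$. Multiply by the rapidly decreasing function $\int y^{-j}\varphi(y)e^{sy}\,dy$ and integrate term by term over the line $\re s=n+1$. The claim follows from Fourier inversion.
\end{proof}

We will apply Lemma \ref{explicit} to functions which oscillate at frequencies in $I=[T,2T]$. If $g$ is smooth and supported in $[x_0-r,x_0+r]$, then integration by parts gives
\begin{equation}\label{ibp}
\left|\int g(x)e^{(s-i\tau)x}\,dx\right|\le C_{j,r}\|g\|_{C^j}\,e^{x_0\re s+r|\re s|}\,(1+|s-i\tau|)^{-j}
\end{equation}
for every $j$. To sum such bounds over $\rho$, we put $q=p+2n+1$ and define
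\[
\omega_{t,R}(s)=e^{t\re s+2R|\re s|}\,\big(1+\dist(s,iI)\big)^{-q},\qquad
\Omega(\beta)=\{s:\re s\ge\beta,\ T/4\le\im s\le3T\}.
\]
For $T\ge4$, the sum of $|m_\rho|$ over $\Omega(\beta)$ is at most $N(\beta,3T)$.

\begin{lem}\label{tail}
Let $R\ge1$ and $\beta\in\R$. There is a constant $C$, depending on $X$, $R$ and $\beta$, such that if $T\ge4$, $2R\le t\le2\log T$, and $|\xi|\le T/2$, then
\[
\sum_{\rho\notin\Omega(\beta)}|m_\rho|\,\omega_{t,R}(\rho-i\xi)\le C\big(1+T^pe^{\beta t}\big).
\]
\end{lem}

\begin{proof}
Since $t\ge2R$, the function $y\mapsto ty+2R|y|$ is nondecreasing. By \eqref{global}, the points with $|\rho|\le4T$ and $\re\rho<\beta$ therefore contribute at most $CT^pe^{\beta t}$. Every other $\rho\notin\Omega(\beta)$ satisfies either $|\rho|>4T$ or $\im\rho\notin[T/4,3T]$. In both cases $\dist(\rho-i\xi,iI)\ge c(T+|\rho|)$. These points contribute at most $Ce^{nt}T^{p-q}$, which is bounded because $e^{nt}\le T^{2n}$.
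\end{proof}

We now turn to the arithmetic input. A \textit{class} will mean a set of the form $\L{}=\LL\cap\Q\ell$ with $\ell\in\LL$, so that the classes partition $\LL$.

\begin{lem}\label{arith}
Suppose that $X$ is arithmetic.
\begin{enumerate}
\item[(a)] Each class generates a cyclic subgroup $\lambda\Z\subset\R$. We call $\lambda>0$ the step of the class. For every $r>0$, only finitely many classes have step at most $r$.
\item[(b)] Lengths which belong to pairwise distinct classes are linearly independent over $\Q$.
\item[(c)] For each $k\ge1$ there is $B_k>0$ with the following property. If $t\ge1$, then every nonzero sum $\pm\ell_1\pm\dots\pm\ell_j$ of $j\le2k$ elements of $\LL\cap[0,t]$ has absolute value at least $e^{-B_kt}$.
\end{enumerate}
\end{lem}

The lemma rests on the well known relation between arithmetic lengths and Salem numbers (see \cite{ERT}). Independence properties related to (b) play a central role in the work of Prasad and Rapinchuk \cite{PR}. We give a direct proof in Appendix \ref{salem}. This is the only place where arithmeticity enters the proof of Theorem \ref{alternative}.

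\section{Reduction via a Frequency Shift}
\label{shift}

Fix $R\ge2$. Call a class \textit{small} if its step is at most $4R$, and let $\lambda_1,\dots,\lambda_J$ be the steps of the small classes. With $c_1$ as in \eqref{weights}, choose an integer $k\ge2$ such that $c_1k\ge3nJ+2$, and set
\begin{equation}\label{parameters}
B=2B_k+3nJ+4n+2,\qquad t_0=\frac{\log T}{B}.
\end{equation}
In this section and the next, $T$ is large. The constants $c$ and $C$ may depend on $X$ and on the parameters that we fix, but never on $T$.

We first find a shift which suppresses the small classes without suppressing everything else.

\begin{prop}\label{choose_xi}
For all large $T$ there is $\xi\in[-T/2,T/2]$ such that the numbers
\[
b_\ell=w_\ell\,(1-e^{-i\xi\ell})
\]
have the following properties. If $\ell\le2t_0$ belongs to a small class, then $|b_\ell|\le1$. In addition,
\begin{equation}\label{survive}
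\sum_{|\ell-t_0|\le1}|b_\ell|^2\ge c\,e^{\delta t_0}.
\end{equation}
\end{prop}

\begin{proof}
Let $Q=\lceil e^{3nt_0}\rceil$, and define
\[
\mathcal B=\left\{\xi\in[-T/2,T/2]:\ \dist\left(\frac{\xi\lambda_j}{2\pi},\Z\right)\le\frac1Q\ \text{ for } 1\le j\le J\right\}.
\]
Divide $(\R/\Z)^J$ into $Q^J$ equal cubes. For one of them, the set of $\xi\in[0,T/2]$ such that $(\xi\lambda_j/2\pi)_j$ lies in that cube has measure at least $TQ^{-J}/2$. Subtracting one of its points carries this set into $\mathcal B$. Hence, for large $T$,
\begin{equation}\label{bohr}
|\mathcal B|\ge Te^{-(3nJ+1)t_0}.
\end{equation}
If $\xi\in\mathcal B$ and $\ell=m\lambda_j\le2t_0$, then $m\le Ct_0$, and so $|b_\ell|\le Ct_0e^{2nt_0}/Q\le1$. Thus every point of $\mathcal B$ has the first property.

To obtain \eqref{survive}, put
\[
W=\sum_{|\ell-t_0|\le1}w_\ell,\qquad p_\ell=\frac{w_\ell}{W},\qquad S(\xi)=\sum_{|\ell-t_0|\le1}p_\ell e^{-i\xi\ell}.
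\]
By \eqref{weights}, the weights occurring in $S$ satisfy $p_\ell\le Ce^{-c_1t_0}$. By Lemma \ref{arith}(a), the steps of all classes are bounded below, so each class has a bounded number of elements in $[t_0-1,t_0+1]$. Every class therefore has total weight at most $Ce^{-c_1t_0}$.

Now suppose that $\ell_1+\dots+\ell_k=\ell_1'+\dots+\ell_k'$. Since lengths are positive, Lemma \ref{arith}(b) forces each $\ell_i'$ to lie in the class of some $\ell_j$. Summing first over the $\ell_i'$, we see that the solutions have total weight at most $(Cke^{-c_1t_0})^k$. For all other tuples, the two sides differ by at least $e^{-2B_kt_0}$, by Lemma \ref{arith}(c). Expanding the power and integrating, we obtain
\begin{equation}\label{high_moment}
\int_{-T/2}^{T/2}|S(\xi)|^{2k}\,d\xi\le T\,(Cke^{-c_1t_0})^k+2e^{2B_kt_0}\le CTe^{-(3nJ+2)t_0},
\end{equation}
where the last inequality uses the choice of $k$ and \eqref{parameters}.

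For large $T$, \eqref{bohr} and \eqref{high_moment} show that $|S(\xi)|\le1/2$ for some $\xi\in\mathcal B$. For this $\xi$,
\[
\sum_{|\ell-t_0|\le1}|b_\ell|^2\ge c_0\sum_{|\ell-t_0|\le1}w_\ell|1-e^{-i\xi\ell}|^2=c_0W\big(2-2\re S(\xi)\big)\ge c_0W.
\]
Together with \eqref{weights}, this proves \eqref{survive}.
\end{proof}

We have no control on how regularly the $b_\ell$ vary. The next lemma locates a window in which, after an exponential weight is introduced, a fixed proportion of their mass lies near the center.

\begin{lem}\label{window}
Fix $0<\ve\le1/2$ and let $M=10n/\ve^2$. For all large $T$ there are $t,a\in\R$ with $|t-t_0|\le\ve t_0$ and $|a|\le M$ such that the numbers
\[
c_\ell=b_\ell e^{-a(\ell-t)},\qquad U=\sum_{|\ell-t|\le R/2}|c_\ell|^2
\]
satisfy
\begin{equation}\label{doubling}
U\ge c\,e^{\delta t_0},\qquad \sum_{|\ell-t|\le2R}|c_\ell|^2\le8U.
\end{equation}
\end{lem}

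\begin{proof}
For $y\in\R$, define
\[
V(y)=\sum_{|\ell-y|\le R/2}d_\ell,\qquad d_\ell=|b_\ell|^2e^{-M(\ell-t_0)^2/t_0}.
\]
By \eqref{survive}, $V(t_0)\ge ce^{\delta t_0}$. Suppose that $|y-t_0|=xt_0$ with $x\ge\ve$. For large $T$, every length occurring in $V(y)$ satisfies $(\ell-t_0)^2\ge x^2t_0^2/2$. Since $2n(1+x)\le4nx^2/\ve^2$, we deduce from \eqref{weights} that
\[
V(y)\le C\exp\Big(t_0\big(2n(1+x)-Mx^2/2\big)\Big)\le Ce^{-nt_0}.
\]
The function $V$ takes finitely many values on bounded intervals. It therefore attains its maximum over $\R$ at some $t$ with $|t-t_0|\le\ve t_0$.

Set $a=M(t-t_0)/t_0$ and $\alpha=e^{-M(t-t_0)^2/t_0}\le1$. Expanding $(\ell-t_0)^2$ about $t$ gives
\[
d_\ell=\alpha|c_\ell|^2e^{-M(\ell-t)^2/t_0}.
\]
Thus $\alpha U\ge V(t)\ge V(t_0)$, which proves the first inequality. On $[t-2R,t+2R]$, the last exponential is at least $1/2$ when $T$ is large. This interval is covered by four intervals of length $R$, so the maximality of $V(t)$ yields
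\[
\frac\alpha2\sum_{|\ell-t|\le2R}|c_\ell|^2\le4V(t)\le4\alpha U.\qedhere
\]
\end{proof}

\section{Explicit Moment Estimates}
\label{moments}

We keep the notation of Section \ref{shift}. Fix once and for all a function $\phi\in C_c^\infty((-1,1))$ with $0\le\phi\le1$ and $\phi=1$ on $[-1/2,1/2]$. For $\tau\in\R$, set
\[
f_\tau(x)=\phi\left(\frac{x-t/2}{R}\right)e^{-a(x-t/2)}e^{-i\tau x}.
\]
For large $T$ we have $2R<t$ and $t+2R\le2t_0$. In particular, $f_\tau$ is supported in $(0,\infty)$. Let $H$ be the operator on $L^2(I)$, $I=[T,2T]$, with kernel
\begin{equation}\label{H_def}
H(\tau,\tau')=\sum_{\ell\in\LL}b_\ell\,(f_\tau*f_{\tau'})(\ell).
\end{equation}
We denote the Schatten norms of operators by $\|\cdot\|_{S_j}$. We first estimate $H$ using the lengths.

\begin{prop}\label{schatten}
There is an absolute constant $C_1\ge1$ such that for all large $T$,
\[
\|H\|_{S_2}^2\ge RTU,\qquad \|H\|_{S_4}^4\le C_1RTU^2.
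\]
\end{prop}

\begin{proof}
Substituting $x=\ell/2+Ry$ in the convolution, we find that
\begin{equation}\label{H_lengths}
H(\tau,\tau')=\sum_{|\ell-t|\le2R}c_\ell\,e^{-i(\tau+\tau')\ell/2}\,\Phi_\ell(\tau-\tau'),
\end{equation}
where
\[
\Phi_\ell(\zeta)=R\int\phi(z+y)\phi(z-y)e^{-iR\zeta y}\,dy,\qquad z=\frac{\ell-t}{2R}.
\]
Two integrations by parts give $|\Phi_\ell(\zeta)|\le C_0R(1+R|\zeta|)^{-2}$, with $C_0$ depending only on $\phi$. Hence
\begin{equation}\label{Phi_bounds}
\|\Phi_\ell\|_{L^1}\le2C_0,\qquad\|\Phi_\ell\|_{L^\infty}\le C_0R,\qquad\int|\zeta||\Phi_\ell(\zeta)|^2\,d\zeta\le C_0^2.
\end{equation}
If $|\ell-t|\le R/2$, then $\phi(z+y)\phi(z-y)=1$ for $|y|\le1/4$, and Plancherel's theorem gives $\|\Phi_\ell\|_{L^2}^2\ge\pi R$. We also note that by Cauchy--Schwarz and \eqref{doubling},
\begin{equation}\label{l1}
\Big(\sum_{|\ell-t|\le2R}|c_\ell|\Big)^2\le Ce^{2nt_0}U.
\end{equation}

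To estimate $\|H\|_{S_2}^2=\iint_{I\times I}|H|^2$, we insert \eqref{H_lengths} and expand the square. With $\zeta=\tau-\tau'$ fixed, $\tau$ runs over an interval of length $(T-|\zeta|)_+$. The diagonal terms are nonnegative, and those with $|\ell-t|\le R/2$ contribute at least $(\pi RT-C_0^2)U$. In a term with $\ell\ne\ell'$, the $\tau$-integral is at most $2/|\ell-\ell'|\le2e^{2B_kt_0}$ in absolute value. By \eqref{Phi_bounds}, \eqref{l1} and \eqref{parameters}, the off-diagonal terms add up to
\[
\mathcal O\big(e^{(2B_k+2n)t_0}U\big)=o(TU).
\]
This proves the first inequality.

For the second, we start from
\[
\|H\|_{S_4}^4=\int_{I^4}H(\tau_1,\tau_2)\overline{H(\tau_3,\tau_2)}H(\tau_3,\tau_4)\overline{H(\tau_1,\tau_4)}\,d\tau_1\,d\tau_2\,d\tau_3\,d\tau_4
\]
and expand it as a sum over quadruples $(\ell_1,\ell_2,\ell_3,\ell_4)$. Fix the differences $\tau_1-\tau_2$, $\tau_3-\tau_2$, and $\tau_3-\tau_4$. Then $\tau_1$ runs over an interval of length at most $T$, and the integrand depends on $\tau_1$ only through $e^{-i\tau_1\Lambda}$, where $\Lambda=\ell_1-\ell_2+\ell_3-\ell_4$. We use the $L^1$ bound in \eqref{Phi_bounds} for three of the factors and the $L^\infty$ bound for the fourth. The contribution of the quadruple is then at most
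\[
8C_0^4R\,|c_{\ell_1}c_{\ell_2}c_{\ell_3}c_{\ell_4}|\,\min\{T,2/|\Lambda|\}.
\]
By Lemma \ref{arith}(c), \eqref{l1} and \eqref{parameters}, the quadruples with $\Lambda\ne0$ contribute
\[
\mathcal O\big(e^{(2B_k+4n)t_0}U^2\big)=o(TU^2).
\]

It remains to consider the case $\ell_1+\ell_3=\ell_2+\ell_4$. If $\ell_1$ and $\ell_3$ lie in different classes, then $\{\ell_1,\ell_3\}=\{\ell_2,\ell_4\}$ by Lemma \ref{arith}(b). Otherwise, the same lemma shows that all four lengths lie in one class. A class which is not small has at most one element in $[t-2R,t+2R]$, so in that case the four lengths are equal. The small classes together have $\mathcal O(1)$ elements in this interval, and each of them satisfies $|c_\ell|\le e^{2MR}$ by Proposition \ref{choose_xi}. Using \eqref{doubling}, we conclude that
\[
\sum_{\Lambda=0}|c_{\ell_1}c_{\ell_2}c_{\ell_3}c_{\ell_4}|\le2(8U)^2+\mathcal O(1).
\]
Since $U\to\infty$, the second inequality holds for large $T$ with $C_1=1024\,C_0^4+1$.
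\end{proof}

Next, we describe the same operator in terms of the resonances.

\begin{prop}\label{decomposition}
Let $\sigma>0$ and $A=2pB$. For all large $T$, we can write $H=F+E$, where
\[
\rank F\le2N(\sigma,3T),\qquad \|E\|_{S_1}\le C\big(1+e^{\sigma t}N(-A,3T)\big).
\]
\end{prop}

\begin{proof}
For $s\in\C$ and $\tau\in I$, let $v_s(\tau)=\int f_\tau(x)e^{sx}\,dx$, and let $P_s$ be the operator with kernel $v_s(\tau)v_s(\tau')$. It has rank at most one, and $\|P_s\|_{S_1}=\|v_s\|_{L^2(I)}^2$. Since $|a|\le M$, we may apply \eqref{ibp} with $x_0=t/2$ and $r=R$ to obtain
\begin{equation}\label{P_bound}
\|P_s\|_{S_1}\le C\,\omega_{t,R}(s).
\end{equation}
Now apply Lemma \ref{explicit} to $\varphi(x)=(1-e^{-i\xi x})(f_\tau*f_{\tau'})(x)$. In view of \eqref{H_def}, this gives
\[
H=\sum_\rho m_\rho\,(P_\rho-P_{\rho-i\xi}).
\]
By \eqref{global} and \eqref{P_bound}, the series converges in $S_1$.

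Let $F$ be the sum of the terms with $\rho\in\Omega(\sigma)$. Its rank is at most $2N(\sigma,3T)$. The terms with $\rho\in\Omega(-A)\setminus\Omega(\sigma)$ have total trace norm at most $Ce^{\sigma t}N(-A,3T)$. For the remaining terms we use Lemma \ref{tail} with the shifts $0$ and $\xi$, which gives the bound $C(1+T^pe^{-At})$. Finally, $T^pe^{-At}\le1$ because $t\ge t_0/2$.
\end{proof}

Comparing the two descriptions of $H$ now gives the alternative.

\begin{proof}[Proof of Theorem \ref{alternative}]
Since $N(\sigma,T)$ is nonincreasing in $\sigma$, we may assume that $0<\sigma<\delta/2$. We may also assume that $K\ge1$. Take $R=24C_1K$, which is legitimate because $C_1$ does not depend on $R$. Choose $\ve\in(0,1/2]$ such that
\[
2\theta:=\frac\delta2-(1+\ve)\sigma>0.
\]
With these choices, Propositions \ref{schatten} and \ref{decomposition} and Lemma \ref{sv} give
\begin{equation}\label{key}
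RTU\le(\rank F)^{1/2}\big(C_1RTU^2\big)^{1/2}+\|E\|_{S_1}^{2/3}\big(C_1RTU^2\big)^{1/3}
\end{equation}
for all large $T$. One of the two terms on the right is at least $RTU/2$.

If it is the first, then $\rank F\ge RT/(4C_1)$, and therefore
\[
N(\sigma,3T)\ge\frac{RT}{8C_1}=3KT.
\]
If it is the second, then by \eqref{doubling},
\[
\|E\|_{S_1}\ge\frac{RT\,U^{1/2}}{(8C_1)^{1/2}}\ge c\,Te^{\delta t_0/2}.
\]
Since $t\le(1+\ve)t_0$, Proposition \ref{decomposition} then implies that for large $T$,
\[
N(-A,3T)\ge c\,Te^{2\theta t_0}=c\,T^{1+2\theta/B}\ge(3T)^{1+\theta/B}.
\]
Replacing $3T$ by $T$ proves the theorem with $A=2pB$ and $\kappa=\theta/B$.
\end{proof}

As explained in Section \ref{introduction}, Corollary \ref{cor} and Theorem \ref{main} follow.

\section{Proof of Theorem \ref{power}}
\label{power_proof}

Here we pair the trace formula with an explicit exponential sum over all possible lengths. The gain comes from the fact that this sum has almost square root cancellation at every frequency in $I$.

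\begin{proof}[Proof of Theorem \ref{power}]
Since traces in $\Gamma$ are integers, every element of $\LL$ has the form
\[
L(m)=2\operatorname{arccosh}(m/2)
\]
for some integer $m\ge3$. Put $Y=T/(\log T)^2$ and $t=2\log Y$, and let $\mathcal M$ be the set of integers $m\ge 3$ with $|L(m)-t|\le2$. This is an interval of integers of size comparable to $Y$. On it, $L'$ is comparable to $Y^{-1}$ and $-L''$ is comparable to $Y^{-2}$. Fix a nonnegative $\varphi\in C_c^\infty((-2,2))$ which equals $1$ on $[-1,1]$, and define
\[
D(\tau)=\sum_{\ell\in\LL}w_\ell\,\varphi(\ell-t)\,e^{-i\tau\ell},\qquad P(\tau)=\sum_{m\in\mathcal M}e^{-i\tau L(m)}.
\]

For each $m\in\mathcal M$, the sum of $|L(m)-L(m')|^{-1}$ over $m'\in\mathcal M\setminus\{m\}$ is $\mathcal O(Y\log Y)=o(T)$. Hence, by \eqref{weights},
\[
\left|\int_ID(\tau)\overline{P(\tau)}\,d\tau\right|=\big(T+o(T)\big)\sum_{\ell}w_\ell\,\varphi(\ell-t)\ge c\,TY^{2\delta}.
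\]
Van der Corput's second derivative test \cite[Theorem 5.9]{Ti} bounds an exponential sum of length $\mathcal O(Y)$, whose phase has second derivative comparable to $\mu$ in absolute value, by $\mathcal O(Y\mu^{1/2}+\mu^{-1/2})$. With $\mu=T/Y^2$, it gives $|P(\tau)|\le CT^{1/2}$ for $\tau\in I$. It follows that
\begin{equation}\label{D_lower}
\int_I|D(\tau)|\,d\tau\ge c\,T^{1/2}Y^{2\delta}.
\end{equation}

On the other hand, Lemma \ref{explicit} and \eqref{ibp} give
\[
\int_I|D(\tau)|\,d\tau\le C\sum_\rho|m_\rho|\,\omega_{t,1}(\rho).
\]
Non-real resonances have real part at most $1/2$, because $\Delta_X$ is self-adjoint. Thus $\omega_{t,1}(\rho)\le Ce^{t/2}=CY$ for $\rho\in\Omega(0)$. Applying Lemma \ref{tail} with $p=2$ and $\beta=\xi=0$ to the other terms, we obtain
\begin{equation}\label{D_upper}
\int_I|D(\tau)|\,d\tau\le C\big(Y\,N(0,3T)+T^2\big).
\end{equation}
Since $\delta>3/4$, we have $T^2=o(T^{1/2}Y^{2\delta})$. For large $T$, \eqref{D_lower} and \eqref{D_upper} therefore yield
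\[
N(0,3T)\ge c\,T^{1/2}Y^{2\delta-1}\ge\frac{c\,T^{2\delta-\frac12}}{(\log T)^2}.
\]
Replacing $3T$ by $T$ completes the proof.
\end{proof}

\appendix

\section{Singular Values and Rank}
\label{singular}

The following elementary inequality was used to obtain \eqref{key}.

\begin{lem}\label{sv}
Let $H=F+E$ be an operator on a Hilbert space, where $F$ has finite rank $r$ and $E$ is of trace class. Then
\[
\|H\|_{S_2}^2\le r^{1/2}\|H\|_{S_4}^2+\|E\|_{S_1}^{2/3}\|H\|_{S_4}^{4/3}.
\]
\end{lem}

\begin{proof}
Let $s_1\ge s_2\ge\cdots$ be the singular values of $H$. By the min-max principle, $s_{r+j}$ is at most the $j$-th singular value of $E$, and so $\sum_{j>r}s_j\le\|E\|_{S_1}$. The claim now follows from H\"older's inequality, which gives
\[
\sum_{j\le r}s_j^2\le r^{1/2}\Big(\sum_js_j^4\Big)^{1/2},\qquad
\sum_{j>r}s_j^2\le\Big(\sum_{j>r}s_j\Big)^{2/3}\Big(\sum_js_j^4\Big)^{1/3}.\qedhere
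\]
\end{proof}

\section{Proof of Lemma \ref{arith}}
\label{salem}

After a conjugation, there is an integer $\nu\ge1$ such that $\gamma^\nu\in O(\mathbf q,\mathcal O_{\mathbb K})$ for all $\gamma\in\Gamma$. If $\gamma$ has translation length $\ell$, then the eigenvalues of $\gamma^\nu$ are $e^{\pm\nu\ell}$ and $n$ numbers of modulus one. The images of this matrix under the other embeddings of $\mathbb K$ preserve definite forms, so all their eigenvalues have modulus one. Regarding $\gamma^\nu$ as an automorphism of the abelian group $\mathcal O_{\mathbb K}^{n+2}$, we conclude that
\begin{equation}\label{salem_property}
\begin{gathered}
\eta=e^{\nu\ell}\text{ is an algebraic unit of degree at most }d=(n+2)[\mathbb K:\Q],\\
\text{and every conjugate of }\eta\text{ other than }\eta^{\pm1}\text{ has modulus one.}
\end{gathered}
\end{equation}
We will also use the fact that there are only finitely many algebraic integers of bounded degree whose conjugates all lie in a given disc.

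\begin{proof}[Proof of (a)]
By \eqref{salem_property}, an embedding of $\Q(\eta)$ in $\C$ which fixes a positive power of $\eta$ also fixes $\eta$. Thus every such power generates $\Q(\eta)$, and this field depends only on the class of $\ell$.

Let $\lambda>0$ belong to the group generated by that class. Then $e^{\nu\lambda}$ is a unit in $\Q(\eta)$, so it has degree at most $d$. Some positive power of it is a positive power of $\eta$, so its conjugates have modulus at most $e^{\nu\lambda}$. Hence only finitely many such $\lambda$ lie in $(0,r]$, even when we let the class vary. It follows that each of the groups is discrete, and therefore cyclic, and that only finitely many of them have step at most $r$.
\end{proof}

\begin{proof}[Proof of (b)]
Let $\ell_1,\dots,\ell_m$ belong to distinct classes, and put $\eta_i=e^{\nu\ell_i}$. Choose a finite Galois extension $\mathbb F\subset\C$ of $\Q$ containing all the $\eta_i$. Let $G$ be its Galois group, and let $\iota\in G$ be complex conjugation. Consider the rational representation $\mathcal O_{\mathbb F}^\times\otimes\Q$ of $G$, written additively. Let $u_i\ne0$ be the image of $\eta_i$ in it, and let $V_i$ be the subrepresentation generated by $u_i$.

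A conjugate $\alpha$ of $\eta_i$ with modulus one satisfies $\alpha\bar\alpha=1$. By \eqref{salem_property}, the projection $\Pi=(1+\iota)/2$ therefore maps $V_i$ onto the line $\Q u_i$. In a decomposition of $V_i$ into irreducible subrepresentations, $\Pi$ preserves each summand, so this line is contained in one of them. Since $u_i$ generates $V_i$, we conclude that $V_i$ is irreducible.

Suppose that $V_i$ and $V_j$ are isomorphic. An isomorphism commutes with $\Pi$, so it sends $u_i$ to a nonzero multiple of $u_j$. Thus, for $g\in G$ and either choice of sign, $gu_i=\pm u_i$ if and only if $gu_j=\pm u_j$. Define
\[
\chi_i(g)=\frac{\log|g\eta_i|}{\nu\ell_i}\in\{-1,0,1\}.
\]
By \eqref{salem_property}, $\chi_i(g)=\pm1$ exactly when $gu_i=\pm u_i$, and hence $\chi_i=\chi_j$. It follows that for $x,y\in\Z$, all conjugates of the unit $\eta_i^x\eta_j^y\in\mathbb F$ have modulus at most $e^{\nu|x\ell_i+y\ell_j|}$. The group $\Z\ell_i+\Z\ell_j$ is therefore discrete. This means that $\ell_i$ and $\ell_j$ are commensurable, so $i=j$.

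The $V_i$ are thus pairwise non-isomorphic irreducible representations, and their sum is direct. An integer relation $\sum x_i\ell_i=0$ gives $\sum x_iu_i=0$, and so all the $x_i$ vanish.
\end{proof}

\begin{proof}[Proof of (c)]
Let $\Lambda\ne0$ be a sum as in the statement. By \eqref{salem_property}, $e^{\nu\Lambda}-1$ is a nonzero algebraic integer of degree at most $d^{2k}$, and each of its conjugates has modulus at most $2e^{2k\nu t}$. Its norm is a nonzero integer, so
\[
|e^{\nu\Lambda}-1|\ge\big(2e^{2k\nu t}\big)^{-d^{2k}}.
\]
If $|\Lambda|\le1$, the left-hand side is at most $\nu e^\nu|\Lambda|$. Since $t\ge1$, the claim follows once $B_k$ is large enough.
\end{proof}

\end{document}
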